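\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\bs}{\bigskip\noindent}
\newcommand{\qed}{\ \rule{6pt}{6pt}}

\begin{document}

\begin{center}
{\Large\bf Non-integrability and smoothness of conjugacies\\ between contact Anosov flows}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bs
{\it Abstract.} We consider contact Anosov flows on compact manifolds of any dimension and show that every continuous time-preserving conjugacy between two of them is a $C^\infty$ diffeomorphism. No bunching or pinching is assumed. It follows that the marked length spectrum of a closed negatively curved manifold determines its volume and the smooth conjugacy class of its geodesic flow. The conjugacy is recovered from the symplectic pairing between the stable and the unstable manifold of one periodic point. We also use this pairing to obtain Lipschitz conjugacies between open billiards.

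\section{Introduction}

A conjugacy between two smooth Anosov flows is in general only H\"older continuous. Contact flows are more rigid: Feldman and Ornstein \cite{FO} found that on three-dimensional manifolds their conjugacies are differentiable. In higher dimensions Gogolev and Rodriguez Hertz \cite{GRH} proved such a result under a bunching condition, which makes the stable and unstable distributions $C^1$. Without it these distributions may be merely H\"older, and as far as we know the problem has remained open, even for geodesic flows. We solve it here.

Let $M$ be a compact connected $C^\infty$ manifold of dimension $2n+1$, let $\alpha$ be a $C^\infty$ contact form on $M$, and let $\phi_t$ be its Reeb flow. If $\phi_t$ is Anosov, it is called a {\it contact Anosov flow}. Objects related to a second such flow will carry primes. A {\it conjugacy} is a homeomorphism $h:M\to M'$ with $h\circ\phi_t=\phi'_t\circ h$ for all $t$.

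Our main result is the following.

\bs
{\sc Theorem 1.1.} {\it Every conjugacy $h$ between two contact Anosov flows is a $C^\infty$ diffeomorphism, and $h^*\alpha'=\alpha$.}

\bigskip

In particular, closed negatively curved manifolds with the same marked length spectrum have the same volume. This and other consequences are discussed in Sect. 6, together with earlier work.

For billiards, the starting point is an idea of Stoyanov \cite{St}. To prove that an open billiard flow is non-integrable on its non-wandering set, he chooses one convenient point $z_0$, matches the unstable manifold of $z_0$ with its stable manifold by a time reversal $\Phi$, and shows that the form $d\alpha(b,d\Phi\cdot b)$ is definite. This step needs no regularity of the laminations. We use such a pairing for a different purpose. It is the leading term of the temporal distance, which every conjugacy preserves. So, wherever it is non-degenerate, it provides coordinates that the conjugacy has to respect.

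For billiards this works at once. Consider two open billiards with smooth strictly convex obstacles satisfying the no-eclipse condition, in any dimension. Let $\Lambda,\Lambda'$ be the trapped sets of their billiard ball maps, and let $\Lambda_0\subset\Lambda$, $\Lambda_0'\subset\Lambda'$ consist of the rays perpendicular to the boundary (see Sect. 5 for details).

\bs
{\sc Proposition 1.2.} {\it Assume that the two billiards have the same marked length spectrum, and let $h:\Lambda\to\Lambda'$ be the map preserving itineraries. Then $h:\Lambda_0\to\Lambda'_0$ is bi-Lipschitz. If both billiards have Lipschitz local stable holonomies, then $h$ is bi-Lipschitz on $\Lambda$.}

\bigskip

A general contact flow has no time reversal. We take $z_0$ periodic and use a normal form chart. The difficulty is that the contribution of a fast direction to the temporal distance is hidden under non-linear terms coming from the slow ones, and the coefficients of these terms are not smooth. We sort all terms by their rates of decay along the periodic orbit and compare the two flows one rate at a time. The non-smooth coefficients are matched along with the coordinates, so they cancel at the later stages. This shows that $h$ is smooth on one unstable manifold. An a priori estimate then spreads the smoothness over $M$.

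Section 2 contains definitions, two classical theorems and an example. Theorem 1.1 is proved in Sections 3 and 4, and Proposition 1.2 in Section 5. Section 6 deals with the marked length spectrum.

\section{Preliminaries}

\subsection{Basic definitions}

We refer to \cite{FH} for the standard facts below. The Anosov splitting is $TM=E^0\oplus E^u\oplus E^s$, where $E^0$ is the direction of the flow and $E^u\oplus E^s=\ker\alpha$. The strong unstable and stable manifolds $W^u(z)$, $W^s(z)$ are $C^\infty$ Legendrian submanifolds. Their local pieces $W^u_\ep(z)$, $W^s_\ep(z)$ depend continuously on $z$ in every $C^k$ topology. A conjugacy maps local strong manifolds into local strong manifolds.

The flow preserves the volume $\alpha\wedge(d\alpha)^n$, so it is transitive. Hence it has periodic points, and for each periodic point $z_0$ the set $\bigcup_t\phi_t(W^u(z_0))$ is dense in $M$.

Given $z_0\in M$ and points $x\in W^s_\ep(z_0)$, $y\in W^u_\ep(z_0)$ close to $z_0$, there is a unique small number $\Delta(x,y)$ such that $\phi_{\Delta(x,y)}(W^s_\ep(y))$ meets $W^u_\ep(x)$. This is the {\it temporal distance}. It is clear from the definition that every conjugacy satisfies
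\begin{equation}\label{inv}
\Delta'(h(x),h(y))=\Delta(x,y).
\end{equation}

We will use two classical results.

\bs
{\sc Symplectic Sternberg theorem} (\cite{BLW}). {\it Let $F$ be a germ of a $C^\infty$ symplectic diffeomorphism at a hyperbolic fixed point. For every $r$ there is $N$, depending only on $r$ and the linear part of $F$, such that any $C^\infty$ symplectic germ with the same $N$-jet is conjugate to $F$ by a $C^r$ symplectic germ tangent to the identity.}

\bs
{\sc Journ\'e's lemma} (\cite{J}). {\it Consider two continuous transverse foliations of complementary dimensions with uniformly $C^\infty$ leaves. If a continuous function is $C^\infty$ along the leaves of both, and its leafwise derivatives are continuous on the manifold, then it is $C^\infty$.}

\subsection{An example}

The following example of de la Llave \cite{L} shows that Theorem 1.1 fails for volume preserving flows. Let $A_1,A_2$ be hyperbolic automorphisms of $\mathbb T^2$ with expanding eigenvalues $\mu_1>\mu_2>1$, let $A_2e=\mu_2e$, $e\ne0$, and set $u(a)=\cos 2\pi a_1$ for $a=(a_1,a_2)\in\mathbb T^2$. The Anosov map $(a,b)\mapsto(A_1a,\,A_2b+u(a)e)$ is conjugate to $A_1\times A_2$ by
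$$(a,b)\longmapsto\Big(a,\ b+\sum_{j\ge0}\mu_2^{-j-1}u(A_1^ja)\,e\Big).$$
The sum has Fourier coefficients of size $\mu_2^{-j}$ at frequencies of size $\mu_1^j$, so it is not Lipschitz. The suspensions with constant roof function are therefore conjugate by a map that is not Lipschitz. For these flows $\Delta\equiv0$, and (\ref{inv}) carries no information.

\section{Smoothness of conjugacies}

In this section we prove Theorem 1.1. Fix a conjugacy $h$ and a periodic point $z_0$ of period $T_0$. The contact structure enters through the following lemma, which is proved in Sect. 4.

\bs
{\sc Lemma 3.1.} {\it The restriction of $h$ to $W^u(z_0)$ is $C^\infty$.}

\bigskip

The next lemma holds for any pair of smooth transitive Anosov flows. Its proof rests on the fact that composition with a contraction damps high derivatives, as in the work of Yomdin \cite{Y} and in the bootstrap arguments of \cite{L}.

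\bs
{\sc Lemma 3.2.} {\it If $h$ is $C^\infty$ on $W^u(z_0)$, then it is $C^\infty$ on every strong unstable manifold, and its derivatives along these manifolds are continuous on $M$.}

\bs
{\it Proof.} Fix Riemannian metrics on $M$ and $M'$, and let $e_z:E^u(z)\to W^u(z)$ be the exponential map of the leaf. Choose $T>0$ so large that $\|d\phi_{-T}|_{E^u}\|\le1/4$, and set
$$h_z=(e'_{h(z)})^{-1}\circ h\circ e_z,\qquad f_z=e_z^{-1}\circ\phi_{-T}\circ e_{\phi_T(z)},\qquad g_z=(e'_{\phi'_T(h(z))})^{-1}\circ\phi'_T\circ e'_{h(z)}.$$
These maps fix $0$. On balls of a fixed small radius, $f_z$ and $g_z$ are bounded in every $C^k$ uniformly in $z$, with $\|Df_z\|\le1/2$ and $\|Dg_z\|\le L$ for some constant $L$. For small $\rho>0$, on the ball $B_\rho$ of radius $\rho$ we have
\begin{equation}\label{rec}
h_{\phi_T(z)}=g_z\circ h_z\circ f_z,\qquad |h_z|\le\omega(\rho).
\end{equation}
Here $\omega(\rho)\le1$ is independent of $z$ and tends to $0$ as $\rho\to0$, because $h$ is uniformly continuous.

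Fix any $k\ge2$ with $2^{-k}L\le1/8$. Below, $C$ denotes constants that may depend on $k$ but not on $z$ or $\rho$. For $z$ in the set $W=\bigcup_t\phi_t(W^u(z_0))$ the map $h_z$ is smooth, so
$$S(z)=\sup_{B_\rho}\|D^kh_z\|,\qquad \tilde S(z)=S(z)+\rho^{-k}$$
are finite. The Landau--Kolmogorov interpolation inequality on $B_\rho$ gives
\begin{equation}\label{LK}
\sup_{B_\rho}\|D^jh_z\|\le C\,\omega(\rho)^{1-j/k}\,\tilde S(z)^{j/k},\qquad 1\le j\le k.
\end{equation}

Differentiate the identity in (\ref{rec}) $k$ times. One term is $Dg_z\cdot D^kh_z(Df_z,\dots,Df_z)$, and its norm is at most $S(z)/8$. Each of the other terms is a product of bounded derivatives of $g_z$ and $f_z$ with $i$ derivatives of $h_z$, of positive orders adding up to some $j\le k$. Moreover $i\ge2$ when $j=k$. By (\ref{LK}) such a term is at most $C\omega(\rho)^{i-j/k}\tilde S(z)^{j/k}$. Thus
$$S(\phi_T(z))\le\tfrac18S(z)+C\omega(\rho)\tilde S(z)+C\tilde S(z)^{1-1/k}.$$
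Now fix $\rho$ so small that $C\omega(\rho)\le1/8$. By Young's inequality there is a constant $C_1$ with
\begin{equation}\label{contr}
S(\phi_T(z))\le\tfrac12S(z)+C_1,\qquad z\in W.
\end{equation}

The function $S$ is bounded by some $S_0$ on the compact set $\phi_{[0,T_0]}(\overline{W^u_\ep(z_0)})$, and for every $z\in W$ the point $\phi_{-mT}(z)$ lies in this set when $m$ is large. So (\ref{contr}) implies $S\le\max\{S_0,2C_1\}$ on all of $W$.

In local continuous frames of $E^u$ and $E'^u$, the map $z\mapsto h_z$ is continuous in $C^0(B_\rho)$. We have shown that it is bounded in $C^k(B_\rho)$ on the dense set $W$. By the Arzel\`a--Ascoli theorem, $h_z\in C^{k-1}(B_\rho)$ for every $z\in M$, and $h_z$ depends continuously on $z$ in $C^{k-1}$. Since $k$ can be arbitrarily large, the lemma follows.\qed

\bs
{\it Proof of Theorem} 1.1. By Lemmas 3.1 and 3.2, $h$ is $C^\infty$ along strong unstable manifolds, with continuous derivatives. Since $h\circ\phi_t=\phi'_t\circ h$, the same is true along weak unstable manifolds. The reversed flows are contact Anosov flows for $-\alpha$ and $-\alpha'$, so it is also true along strong stable manifolds. Journ\'e's lemma shows that $h$ is $C^\infty$, and by symmetry so is $h^{-1}$. Finally, $dh$ maps the Reeb field of $\alpha$ to that of $\alpha'$, and it maps $\ker\alpha=E^u\oplus E^s$ to $\ker\alpha'$. Hence $h^*\alpha'=\alpha$.\qed

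\section{Proof of Lemma 3.1}

\subsection{Admissible charts}

Take a small flow box at $z_0$ and let $\Sigma$ be the space of its orbit segments. The form $d\alpha$ is symplectic on $\Sigma$, and $\phi_{T_0}$ induces a symplectic germ $F$ at $z_0$. Let $A$ be the restriction of $dF(z_0)$ to $E^u(z_0)$. Call $\lambda>0$ an {\it exponent} if $A$ has an eigenvalue of modulus $e^\lambda$. Let $V_\lambda$ be the sum of the corresponding generalized eigenspaces, and set $V_\lambda=0$ if $\lambda$ is not an exponent.

We use coordinates $(q,\eta)\in\R^n\times\R^n$ on $\Sigma$, centred at $z_0$, in which
$$d\alpha=\sum_i dq_i\wedge d\eta_i,\qquad dF(0)=A_0={\rm diag}(A,A^{-T}),$$
and each $V_\lambda$ is a coordinate subspace of the $q$-space. If $q_i$ is a coordinate on $V_\lambda$, we give $q_i$ and $\eta_i$ the {\it weight} $\lambda$. The weight of a monomial in $q$, or in $\eta$, is the sum of the weights of its factors. Let $\delta^s$ be the linear map equal to $e^{s\lambda}$ on $V_\lambda$, and set
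$$D^s(q,\eta)=(\delta^sq,\delta^{-s}\eta).$$
A monomial in $(q,\eta)$ is $D^s$-invariant exactly when its weights in $q$ and in $\eta$ are equal.

Such a chart, of class $C^r$, is called {\it admissible} if in these coordinates $F$ is real analytic and commutes with $D^s$ near $0$ for small $s$. In that case every monomial in the $\eta$-component of $F$ contains some $\eta_i$, and every monomial in the $q$-component contains some $q_i$. So $\{\eta=0\}$ and $\{q=0\}$ are invariant, and they are the local unstable and stable manifolds of $F$.

Admissible charts exist for every $r$. Indeed, start with a smooth Darboux chart and write formally $F=A_0\circ\exp X_H$, where $X_H$ is the Hamiltonian field of a series $H$ of order at least $3$. Conjugation by $\exp X_G$, with $G$ homogeneous of degree $j$, leaves the terms of $H$ of lower degree unchanged and changes those of degree $j$ by $\pm(G-G\circ A_0)$. On the span of the monomials that are not $D^s$-invariant, $G\mapsto G\circ A_0$ has no eigenvalue of modulus $1$. So these monomials can be removed from $H$ up to any finite order. Then $F$ agrees to an arbitrarily high order with $A_0\circ\exp X_{H_0}$, where $H_0$ is a $D^s$-invariant polynomial, and the Sternberg theorem gives the chart.

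In an admissible chart the form $\alpha+\eta\cdot dq$ is closed on the flow box. So $\alpha=dt-\eta\cdot dq$ for a function $t$ with $t(z_0)=0$, and the flow is the translation in $t$. Since strong manifolds are Legendrian, locally
$$W^u(z_0)=\{\eta=0,\ t=0\},\qquad W^s(z_0)=\{q=0,\ t=0\}.$$
We identify $y\in W^u(z_0)$ with its $q$-coordinate and $x\in W^s(z_0)$ with its $\eta$-coordinate. On these points $\phi_{T_0}$ acts as $F$. For small $x$ and $y$ the Legendrian property gives functions $\varphi_x,\psi_y$ such that locally
$$W^u(x)=\{\eta=\nabla\varphi_x(q),\ t=\varphi_x(q)\},\qquad W^s(y)=\{q=\nabla\psi_y(\eta),\ t=q\cdot\eta-\psi_y(\eta)\},$$
$$\varphi_x(0)=\psi_y(0)=0,\qquad\nabla\varphi_x(0)=x,\qquad\nabla\psi_y(0)=y.$$
On a fixed ball these functions depend continuously on $x$ and $y$ in $C^{r-1}$, and $\varphi_0=\psi_0=0$.

For $\varphi,\psi$ small in $C^2$, the function $\varphi(q)+\psi(\eta)-q\cdot\eta$ has a unique critical point near $0$. It is the fixed point of the contraction $(q,\eta)\mapsto(\nabla\psi(\eta),\nabla\varphi(q))$. Denote the critical value by $\mathcal C(\varphi,\psi)$. For $(\varphi_x,\psi_y)$ the critical point is the intersection of the projections of the two leaves to $\Sigma$, and the critical value is the difference of their $t$-coordinates. Thus
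\begin{equation}\label{crit}
\Delta(x,y)=\mathcal C(\varphi_x,\psi_y).
\end{equation}

\subsection{Separation of the rates of decay}

Take admissible charts for $\phi_t$ at $z_0$ and for $\phi'_t$ at $h(z_0)$, which has the same period. Write $x'=h(x)$ and $y'=h(y)$. Let $\lambda_-$ and $\lambda_+$ be the smallest and the largest among the exponents of both $F$ and $F'$. Fix $N$ with $N\lambda_->2\lambda_+$, and assume $r\ge N+3$.

Let $J$ be the space of real polynomials on $\R^n$ of degree at most $N$ that vanish at $0$, and let $j\varphi\in J$ be the Taylor polynomial of $\varphi$. We use the coefficients as coordinates on $J$, and give the coefficient of a monomial the weight of that monomial. Then $\varphi\mapsto\varphi\circ\delta^{-s}$ multiplies a coordinate of weight $w$ by $e^{-sw}$.

By the implicit function theorem $\mathcal C$ is analytic near $0\in J\times J$. The substitution $(q,\eta)\mapsto D^s(q,\eta)$ shows that $\mathcal C(\varphi\circ\delta^{-s},\psi\circ\delta^s)=\mathcal C(\varphi,\psi)$. Hence the Taylor series of $\mathcal C$ has the form
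$$\mathcal C=\sum_w\mathcal C_w,$$
where $\mathcal C_w$ is a polynomial that has weight $w$ in the coefficients of $\varphi$ and also weight $w$ in those of $\psi$. The sum runs over the discrete set of sums of exponents, and we put $\mathcal C_w=0$ for other $w$.

\bs
{\sc Lemma 4.1.} {\it In any admissible charts, for all small $x,y$ and all $w\le\lambda_+$,}
\begin{equation}\label{match}
\mathcal C_w(j\varphi_x,j\psi_y)=\mathcal C'_w(j\varphi'_{x'},j\psi'_{y'}).
\end{equation}

\noindent
{\it Proof.} For small $\varphi\in J$, the image under $F$ of the graph of $\nabla\varphi$ is, near $q=0$, the graph of the gradient of a function vanishing at $0$. Let $\hat F(\varphi)\in J$ be its Taylor polynomial. Since $F$ preserves $\{q=0\}$, this polynomial depends only on the $N$-jet of the original function at $0$. Therefore
$$j\varphi_{F^mx}=\hat F^m(j\varphi_x),\qquad m\ge0.$$
The map $\hat F$ is analytic and fixes $0$. It commutes with $\varphi\mapsto\varphi\circ\delta^{-s}$, because $F$ commutes with $D^s$. So each coordinate of $\hat F(\varphi)$ of weight $w$ is a polynomial of weight $w$ in the coordinates of $\varphi$.

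The differential of $\hat F$ at $0$ is $\varphi\mapsto j(\varphi\circ F^{-1}|_{\eta=0})$. It is block triangular with respect to the degree, with diagonal part $\varphi\mapsto\varphi\circ A^{-1}$. So its eigenvalues on the part of $J$ of weight $w$ have modulus $e^{-w}$. Composition with $\hat F$ acts linearly on the finite dimensional space of polynomials of weight $w$ on $J$. This action is again block triangular with respect to the degree, and its eigenvalues are products of the previous ones. They also have modulus $e^{-w}$.

Call $Q(m)=\sum_ip_i(m)\zeta_i^m$ a {\it quasi-polynomial} if the sum is finite, the $p_i$ are polynomials and $|\zeta_i|=1$. We have shown that a polynomial of weight $w$ on $J$, evaluated at $j\varphi_{F^mx}$, equals $e^{-wm}$ times a quasi-polynomial for all $m\ge0$. The same holds for $j\psi_{F^{-m}y}$, with $F^{-1}$ in place of $F$. Consequently
\begin{equation}\label{quasi}
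\mathcal C_w(j\varphi_{F^mx},j\psi_{F^{-m}y})=e^{-2wm}Q_w(m),\qquad m\ge0,
\end{equation}
for a quasi-polynomial $Q_w$ depending on $x$ and $y$.

In particular, for every $\ep>0$ each coordinate of weight $w$ of these two jets is $o(e^{-(1-\ep)wm})$. The Taylor series of $\mathcal C$ converges absolutely near $0$ and the set of weights is discrete. So the sum of the terms (\ref{quasi}) with $w>\lambda_+$ is $O(e^{-(2\lambda_++\ep_1)m})$ for some $\ep_1>0$.

It remains to compare $\mathcal C(\varphi_x,\psi_y)$ with $\mathcal C(j\varphi_x,j\psi_y)$. Join the two pairs of functions by a segment. Along it the critical point is $O(|x|+|y|)$, and the derivative of the critical value is the difference of the functions at that point. So the two values differ by $O((|x|+|y|)^{N+1})$. At $(F^mx,F^{-m}y)$ this is $O(e^{-N\lambda_-m})$. Using (\ref{crit}) and decreasing $\ep_1$, we get
\begin{equation}\label{asym}
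\Delta(F^mx,F^{-m}y)=\sum_{w\le\lambda_+}e^{-2wm}Q_w(m)+O(e^{-(2\lambda_++\ep_1)m}).
\end{equation}

By (\ref{inv}), the left side equals $\Delta'(F'^mx',F'^{-m}y')$, which has an expansion of the same form. A quasi-polynomial that tends to $0$ vanishes identically, since otherwise the coefficient of its highest power of $m$ has positive mean square. By induction on $w$ it follows that $Q_w=Q'_w$ for all $w\le\lambda_+$. Taking $m=0$ in (\ref{quasi}) gives (\ref{match}).\qed

\subsection{Matching the two flows}

Denote by $\varphi^\lambda$ and $\varphi^{<\lambda}$ the parts of $j\varphi$ of weight $\lambda$ and of weight less than $\lambda$. For a vector $q$, let $q_\lambda$ and $q_<$ be its components of weight $\lambda$ and of weight less than $\lambda$. Let $\pp$ be the span of the monomials of weight $\lambda$ in $q_<$. All of them have degree at least $2$, and
$$\varphi_x^\lambda(q)=x_\lambda\cdot q_\lambda+a_x(q_<),\qquad\psi_y^\lambda(\eta)=y_\lambda\cdot\eta_\lambda+b_y(\eta_<),\qquad a_x,b_y\in\pp.$$

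We first isolate the part of $\mathcal C_\lambda$ that involves coefficients of weight $\lambda$. A monomial of $\mathcal C_\lambda$ containing such a coefficient of $\varphi$ is linear in $\varphi$. When $\varphi=0$ the critical point is $(y,0)$, where $y=\nabla\psi(0)$, so the part of $\mathcal C$ linear in $\varphi$ is $\varphi(y)$. These monomials therefore add up to $\varphi^\lambda(y)$. In the same way, those containing a coefficient of $\psi$ of weight $\lambda$ add up to $\psi^\lambda(x)$. The term $x_\lambda\cdot y_\lambda$ is the only one counted twice. Hence
\begin{equation}\label{top}
\mathcal C_\lambda(j\varphi_x,j\psi_y)=x_\lambda\cdot y_\lambda+a_x(y_<)+b_y(x_<)+\mathcal C_\lambda(\varphi_x^{<\lambda},\psi_y^{<\lambda}).
\end{equation}
The polynomials in the last term depend only on variables of weight less than $\lambda$, so this term can be computed in the space of those variables alone.

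Only finitely many $\lambda\le\lambda_+$ are sums of exponents of $F$ or of $F'$. We go through them in increasing order and show that the admissible charts can be chosen so that
\begin{equation}\label{ind}
\dim V_\mu=\dim V'_\mu,\qquad\varphi_x^\mu=\varphi'^{\,\mu}_{x'},\qquad\psi_y^\mu=\psi'^{\,\mu}_{y'}
\end{equation}
for all $\mu\le\lambda$ and all small $x,y$.

Assume (\ref{ind}) for $\mu<\lambda$; at the first step this is vacuous. Comparing linear terms gives $x'_<=x_<$ and $y'_<=y_<$. The last term in (\ref{top}) is the same for the two flows, so Lemma 4.1 yields
\begin{equation}\label{key}
x_\lambda\cdot y_\lambda+a_x(y_<)+b_y(x_<)=x'_\lambda\cdot y'_\lambda+a'_{x'}(y_<)+b'_{y'}(x_<).
\end{equation}
We make no regularity assumption on the dependence of $a_x,b_y,a'_{x'},b'_{y'}$ on $x$ and $y$.

\bs
{\it Step 1: the pairing is non-degenerate at weight $\lambda$.} Let $\mathcal E^s$ be the space of functions of $x$ near $0$ modulo $\{P(x_<):P\in\pp\}$, and define $\mathcal E^u$ similarly for $y$. In $\mathcal E^s\otimes\mathcal E^u$ the identity (\ref{key}) becomes
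\begin{equation}\label{tensor}
\sum_i x_{\lambda,i}\otimes y_{\lambda,i}=\sum_i x'_{\lambda,i}\otimes y'_{\lambda,i}.
\end{equation}
Identify $W^u(z_0)$ with $W^s(z_0)$ by the involution $\Phi(q,\eta)=(\eta,q)$. As for the reversal in \cite{St}, the pairing is then definite: the left side of (\ref{tensor}) is a sum of squares. The squared elements are linearly independent, since $y$ ranges over an open set and the elements of $\pp$ do not involve $y_\lambda$. So this tensor has rank $\dim V_\lambda$.

The same applies to the right side, because $h$ is a homeomorphism and so $x'$ and $y'$ also range over open sets. Two shortest representations of a tensor differ by a change of basis. Hence $\dim V_\lambda=\dim V'_\lambda$, and
\begin{equation}\label{lin}
y'_\lambda=Ly_\lambda+P_1(y_<),\qquad x'_\lambda=L^{-T}x_\lambda+P_2(x_<)
\end{equation}
for an invertible matrix $L$ and vectors $P_1,P_2$ with entries in $\pp$.

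\bs
{\it Step 2: changes of chart.} The linear change $(q_\lambda,\eta_\lambda)\mapsto(Lq_\lambda,L^{-T}\eta_\lambda)$ keeps the chart of $F$ admissible and does not affect lower weights. So we may assume $L=I$.

Next, let $R(q,\eta)$ be a polynomial whose monomials have degree at least $3$, weight $\lambda$ in $q$ and weight $\lambda$ in $\eta$. Compose the chart of $F$ with the time-one map of the system $\dot q=\partial_\eta R$, $\dot\eta=-\partial_qR$. This map is analytic, symplectic, tangent to the identity and commutes with $D^s$, so the new chart is admissible. Along the system the generating functions of the leaves satisfy the Hamilton--Jacobi equations
$$\dot\varphi=-R(q,\nabla\varphi),\qquad\dot\psi=R(\nabla\psi,\eta).$$
The right sides contain no monomials of weight less than $\lambda$, so (\ref{ind}) is preserved for $\mu<\lambda$. At weight $\lambda$ they give
\begin{equation}\label{HJ}
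\dot\varphi^\lambda(q)=-R(q,\nabla\varphi(0)),\qquad\dot\psi^\lambda(\eta)=R(\nabla\psi(0),\eta).
\end{equation}

The choice $R=\eta_\lambda\cdot P_1(q_<)$ replaces $y_\lambda$ by $y_\lambda+P_1(y_<)$ and leaves $x$ unchanged. The choice $R=-q_\lambda\cdot P_2(\eta_<)$ replaces $x_\lambda$ by $x_\lambda+P_2(x_<)$ and leaves $y$ unchanged. After these two changes, $x'_\lambda=x_\lambda$ and $y'_\lambda=y_\lambda$.

\bs
{\it Step 3: the non-linear coefficients.} Lemma 4.1 holds in all admissible charts, so (\ref{key}) is still valid. It now reads
$$a_x(y_<)-a'_{x'}(y_<)=b'_{y'}(x_<)-b_y(x_<).$$
For each $x$ the left side is an element of $\pp$ evaluated at $y_<$, and for each $y$ the right side is an element of $\pp$ evaluated at $x_<$. So both sides equal $R(y_<,x_<)$ for some $R\in\pp\otimes\pp$. Since $x_<$ and $y_<$ range over open sets,
$$a_x-a'_{x'}=R(\cdot\,,x_<),\qquad b'_{y'}-b_y=R(y_<,\cdot\,).$$
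Apply the change of Step 2 with the Hamiltonian $R(q_<,\eta_<)$. It has degree at least $2$ in $q$ and in $\eta$, so its flow fixes both axes pointwise. By (\ref{HJ}) it replaces $a_x$ by $a'_{x'}$ and $b_y$ by $b'_{y'}$. This proves (\ref{ind}) for $\mu=\lambda$ and completes the induction.

\bigskip

When $\lambda=\lambda_+$, the linear terms in (\ref{ind}) give $y'=y$. Thus, in suitable $C^r$ charts, $h$ is the identity on $W^u(z_0)$ near $z_0$. Since $h=\phi'_{mT_0}\circ h\circ\phi_{-mT_0}$ for all $m$, the map $h$ is $C^r$ on all of $W^u(z_0)$. As $r$ is arbitrary, Lemma 3.1 is proved.\qed

\section{Open billiard flows}

In this section we prove Proposition 1.2. Here the reversal is given by the geometry, and no normal form is needed.

Let $K\subset\R^d$ be a union of $k_0\ge3$ disjoint compact convex domains whose boundaries are $C^\infty$ and have positive definite second fundamental forms. Assume the {\it no-eclipse condition}: no component meets the convex hull of two others. A ray leaving $\partial K$ is described by a point $(z,\xi)\in T^*\partial K$, where $\xi$ is the tangential part of its direction. Let $B$ be the billiard ball map and $\tau$ the length of the segment up to the next reflection.

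The trapped set $\Lambda$ of $B$ is hyperbolic. Itineraries identify it, by a bi-H\"older map, with the set of two-sided sequences in $\{1,\dots,k_0\}$ having no equal neighbours. A second obstacle $K'$ with $k_0$ components has {\it the same marked length spectrum} if closed trajectories with equal itineraries have equal lengths.

The reversal $\iota(z,\xi)=(z,-\xi)$ satisfies $\iota B\iota=B^{-1}$ and reverses itineraries, so it commutes with $h$. Its fixed set in $\Lambda$ is $\Lambda_0$, which we regard as a subset of $\partial K$. In particular $h(\Lambda_0)=\Lambda_0'$.

For $z\in\Lambda_0$ the local unstable manifold of $(z,0)$ is the graph of $d\varphi_z$, where $\varphi_z$ is a function on a ball of fixed radius in $\partial K$ with $\varphi_z(z)=0$ and $d\varphi_z(z)=0$. It depends continuously on $z$ in $C^3$. The local stable manifold is the graph of $-d\varphi_z$. The Hessian $H_z$ of $\varphi_z$ at $z$ is the sum of the second fundamental forms of $\partial K$ and of the incoming unstable front, so it is uniformly positive definite. The operator $2H_z$ is the pairing of \cite[Lemma 3.1]{St}, evaluated on the boundary.

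\bs
{\it Proof of Proposition} 1.2. For close points $z,\tilde z\in\Lambda_0$, let $p\in\Lambda$ be the point with the past of $z$ and the future of $\tilde z$, and set
$$\ell(z,\tilde z)=\sum_{j<0}\big[\tau(B^jp)-\tau(B^jz)\big]+\sum_{j\ge0}\big[\tau(B^jp)-\tau(B^j\tilde z)\big].$$
The first variation formula $d\tau=B^*(\xi\cdot dz)-\xi\cdot dz$ shows that the first sum is the value of $\varphi_z$ at the base point of $p$. By reversal, the second is the value of $\varphi_{\tilde z}$ there. The point $p$ lies on the graphs of both $d\varphi_z$ and $-d\varphi_{\tilde z}$, so its base point is the critical point of the locally strictly convex function $\varphi_z+\varphi_{\tilde z}$. Thus $\ell$ is symmetric, and Taylor's formula gives
\begin{equation}\label{sq}
\ell(z,\tilde z)=\min(\varphi_z+\varphi_{\tilde z})=\tfrac14\langle H_z(\tilde z-z),\tilde z-z\rangle+o(|\tilde z-z|^2)
\end{equation}
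in local coordinates, uniformly in $z$.

By the Liv\v sic theorem, $\tau'\circ h=\tau+u\circ B-u$ for a H\"older function $u$ on $\Lambda$. Substituting this in the two sums, we get
$$\ell'(h(z),h(\tilde z))-\ell(z,\tilde z)=u(\tilde z)-u(z).$$
The left side is symmetric in $z,\tilde z$ and the right side is antisymmetric, so both vanish. By (\ref{sq}), $|h(\tilde z)-h(z)|$ is comparable to $|\tilde z-z|$ for close points. Since $h$ is a homeomorphism of compact sets, it is bi-Lipschitz on $\Lambda_0$.

Now assume that the local stable holonomies are Lipschitz. Take close points $p,\tilde p\in\Lambda$ on one local unstable manifold, and let $z,\tilde z\in\Lambda_0$ have the same futures as $p,\tilde p$. The zero section is uniformly transverse to the stable direction on $\Lambda_0$, because $H_z>0$. For a fixed large $j$, the pair $B^jz,B^j\tilde z$ is the image of $B^jp,B^j\tilde p$ under a local stable holonomy onto the $B^j$-image of the zero section. Hence ${\rm dist}(p,\tilde p)$ is comparable to $|z-\tilde z|$, and the same holds for $K'$. So $h$ is bi-Lipschitz along unstable manifolds, and by reversal along stable ones. The local product structure of $\Lambda$ and $\Lambda'$ completes the proof.\qed

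\bigskip

The holonomies are Lipschitz under the pinching condition (P) of \cite{St}; see the discussion of (P) there and \cite{PSW}. For billiards satisfying (P), the marked length spectrum therefore determines the Hausdorff dimension of $\Lambda$. We do not prove higher regularity for billiards. The argument in Sect. 4 uses that $x$ and $y$ range over open sets, while $\Lambda$ may lie in a proper submanifold, as in \cite[Example 2.1]{St}. In the plane, conjugacies smooth in the sense of Whitney were obtained by Florio and Leguil \cite{FL}.

\section{The marked length spectrum}

Let $X$ and $X'$ be closed connected Riemannian manifolds of negative sectional curvature. They have {\it the same marked length spectrum} if there is an isomorphism $\pi_1(X)\to\pi_1(X')$ under which corresponding closed geodesics have equal lengths. It is classical that the geodesic flows are then conjugate by a homeomorphism (see \cite{H1}). These flows are contact Anosov flows for the Liouville forms.

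\bs
{\sc Corollary 6.1.} {\it If $X$ and $X'$ have the same marked length spectrum, then their geodesic flows are conjugate by a $C^\infty$ diffeomorphism preserving the Liouville forms, and ${\rm vol}(X)={\rm vol}(X')$.}

\bs
{\it Proof.} The first statement is Theorem 1.1. If $\dim X=n+1$, the integral of $|\alpha\wedge(d\alpha)^n|$ over the unit tangent bundle is $n!\,{\rm vol}(S^n)\,{\rm vol}(X)$, and this integral is preserved.\qed

\bigskip

Another immediate consequence of Theorem 1.1 is the following.

\bs
{\sc Corollary 6.2.} {\it If two contact Anosov flows are conjugate, then the linearized Poincar\'e maps of corresponding closed orbits are symplectically conjugate. The contact volumes are equal, and the normalized volume measures have the same Lyapunov exponents and the same entropy. Every homeomorphism commuting with a contact Anosov flow is a $C^\infty$ diffeomorphism preserving the contact form.}

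\bigskip

Burns and Katok \cite{BK} conjectured that manifolds with the same marked length spectrum are isometric. This was proved for surfaces by Otal \cite{O} and Croke \cite{C}, for locally symmetric $X$ by Hamenst\"adt \cite{H2} using \cite{BCG}, and for nearby metrics by Guillarmou and Lefeuvre \cite{GL}. We do not prove the conjecture. Corollary 6.1 reduces it to the case of smoothly conjugate flows.

The equality of volumes has long been a test case for the conjecture (see \cite{CD}). Hamenst\"adt \cite{H2} proved it when one of the flows has a $C^1$ Anosov splitting. The results of \cite{GRH}, which apply for example to $1/4$-pinched metrics, give a conjugacy of class $C^r$ for some $r\in[1,2)$, and of class $C^\infty$ under further assumptions. Both works differentiate along the invariant distributions. In Sect. 4 no derivative is taken across the leaves, and this is why no pinching is needed.

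The proof also draws on other earlier work. The relation between the temporal distance and $d\alpha$ for H\"older splittings is developed by Liverani \cite{Li}. The idea of proving smoothness by finding functions that the conjugacy must match is due to Gogolev and Rodriguez Hertz (see \cite{GRH}). Asymptotic expansions of periods near a periodic orbit, combined with Birkhoff normal forms, were used for planar open billiards in \cite{BDKL} and \cite{DKL}. The new step is the induction in Sect. 4.3, which allows any number of exponents and any resonances among them.

\end{document}
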